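\documentclass[a4paper,11pt]{article}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{assumptions}{Assumptions}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\mathrm{i}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rank}{rank}
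\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\re}{Re}

\title{An Area Law for Gapped Two-Dimensional Spin Systems with Power-Law Interactions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study quantum spin systems on the square lattice whose interactions decay like
$r^{-\alpha}$ with $\alpha>4$, a class that contains van der Waals interactions.
If the ground state is unique and gapped, we prove that the entanglement entropy of
every region is at most a constant times the length of its boundary. Only the gap of
the full Hamiltonian is used. This extends the recent two-dimensional area law for
interactions of finite range. The main tool is an operator inequality which shows that
imaginary time evolution under positive local terms moves information at an essentially
diffusive speed. The argument does not rely on the finite-range theorem, and on square
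domains it gives a short proof of that theorem as well.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

A state of $n$ spins is a tensor of order $n$, and a generic such tensor admits no
economical description. Ground states of gapped Hamiltonians are expected to be
exceptional. The \emph{area law} asserts that the entanglement entropy $S(A)$ of a region
$A$ is controlled by the size of its boundary $\partial A$ rather than by its volume.
It is the usual rationale for tensor network methods, see \cite{ECP}.

In many systems to which these methods are applied the interactions do not have finite range.
Planar arrays of Rydberg atoms, for instance, are coupled by a potential
proportional to $r^{-6}$. To see the effect of such tails, take two qubits at distance
$r$, place each in a unit field, and couple them transversally with strength $r^{-\alpha}$.
Their mutual information in the ground state is of order $r^{-2\alpha}\log r$. This is small
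enough to suggest that the area law survives. It also points to two obstacles to a proof.

\emph{No truncation at a fixed range:} Deleting all terms longer than $r$ near a square
of side $\ell$ can change the Hamiltonian by $\ell^2r^{2-\alpha}$ in norm. In the absence of a
stability hypothesis, the gap is therefore under control only if $r$ is a fixed power of $\ell$.

\emph{No rapidly decaying errors:} The Schmidt weights of a region are of size about
$e^{-S(A)}$, whereas the errors made in localizing an operator are only polynomially small.
By the example, this is a feature of the ground state itself.

\subsection{Conceptual Preview}

Our aim is a \emph{decoupling estimate} for a rectangle $X$ of size $\ell$ and the set $F$ of
sites at distance more than $5\ell^{1-\zeta}$ from it. For some $\zeta>0$, we show that the
mutual information satisfies
\begin{equation}\label{eq:aim}
 I(X:F)\le C\ell^{-\zeta}S(X)+C\sqrt\ell .
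\end{equation}
Polynomially small relative errors of this kind suffice. They can be summed over a Whitney
decomposition of $A$ and then absorbed in the quantity to be estimated.

There are three ingredients in \eqref{eq:aim}. The first is a preliminary bound
$S(X)\le C\ell^{2-\vartheta}$. The second is a unitary change of frame, obtained by slowly
switching off the long interactions near $X$. In the new frame the state is close to
the gapped ground state of a sum $H^+$ of \emph{positive} terms. Those near $X$ may have large
diameter, but each involves few sites.

The third ingredient concerns tests $g_L$ and $g_R$ that look for correlations between
an external reference and a region around $X$ or around $F$, respectively. We prove that
\begin{equation}\label{eq:preview}
 e^{-TH^+}(g_L\otimes g_R)^{1-\eta}\,e^{-TH^+}\le e^{C\eta T}\,G_L\otimes G_R ,
\end{equation}
where $\eta$ is small and $G_L,G_R$ are tests on regions enlarged by $w\approx\ell^{1-\zeta}$.
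Here $T$ may be almost as large as $w^2$. By the first ingredient we can take $T$
proportional to $S(X)$. At such times the gap makes $e^{-TH^+}$ exponentially close to
a multiple of the ground state projection. Since \eqref{eq:preview} contains no additive error,
this exponential accuracy is retained.

\subsection{What is New?}

Earlier area laws for gapped systems fall roughly into two groups. In the first, the
interactions have finite range. Chains were treated by Hastings \cite{H07}, see also \cite{AKLV}.
In two dimensions, Anshu, Arad and Gosset \cite{AAG} obtained a nearly linear bound for
locally gapped frustration-free systems, and a recent preprint of OpenAI \cite{OAI} proves
the area law from the global gap alone. The second group allows power-law interactions.
Kuwahara and Saito \cite{KS} proved the area law for chains with $\alpha>2$. In the plane,
Gong, Foss-Feig, Brand\~ao and Gorshkov \cite{GFBG} require $\alpha>6$ and, in addition,
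a gapped path to a ground state already known to obey an area law. Kac-normalized
interactions with $\alpha<2$ form a different regime, studied in \cite{KK}.

The present result needs neither finite range nor a path. Its precise form is Theorem \ref{thm:main}.
\medskip

\noindent\textbf{Main result (informal):} \emph{If a spin Hamiltonian on a finite part of
$\Z^2$ has pair interactions of size $O(r^{-\alpha})$ with $\alpha>4$ and a unique gapped
ground state, then $S(A)\le C|\partial A|$ for every region $A$, uniformly in the system size.}
\medskip

We know of no earlier area law for general power-law interactions in two dimensions that assumes only a
gap, for any value of $\alpha$.

The closest work is \cite{OAI}, and we use several of its ideas. The optimization over nested
filters in \S\ref{sec:sub} is taken from there and adapted to terms that cross many cuts.
Also from \cite{OAI} come the use of absolute values to produce positive terms, the use of
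randomly moving cuts and of an entangled reference, and the cancellation between two
families of regions in \S\ref{sec:area}. The proof in \cite{OAI} goes on to use tensor powers
of the system, constraints with rapidly decaying tails, and an amplification to
superpolynomially small mutual information. The last of these is unavailable for power laws,
by the example above. The new elements here are the change of frame in
Proposition \ref{prop:parent}, the inequality \eqref{eq:preview} with its proof by complex
interpolation, and the passage from it to the area law without amplification. Diffusive
behavior of imaginary time evolution has been exploited before, in other forms, in \cite{GH,KAA}.

\subsection{Layout}

The assumptions and some standard tools are collected in \S\ref{sec:prelim}, and
\S\ref{sec:sub} contains the preliminary entropy bound. In \S\ref{sec:parent} we construct
$H^+$. The inequality \eqref{eq:preview} is the subject of \S\ref{sec:imag}. In \S\ref{sec:area}
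we derive \eqref{eq:aim} and the main theorem.

\section{Preliminaries}\label{sec:prelim}

Distances on $\Z^2$ refer to the maximum norm. Each site carries a Hilbert space of
dimension at most $q$, where $q\ge2$, and the dimension is one outside a finite set $\Lambda$. Thus every
$A\subset\Z^2$ has a finite-dimensional space $\cH_A$. We write $\partial A$ for the set of
nearest-neighbor edges of $\Z^2$ with exactly one endpoint in $A$. A set \emph{crosses} $A$ if it
meets both $A$ and its complement.

\begin{assumptions}\label{ass}
The Hamiltonian is $H=\sum_{\emptyset\ne Z\subset\Lambda}H_Z$, with $H_Z$ self-adjoint and
supported on $Z$. For some $k$, $J$, $\eps\in(0,1]$ and $\gamma>0$ the following hold.
\begin{enumerate}[{\rm(i)}]
\item $H_Z=0$ whenever $|Z|>k$.
\item For all $x\in\Z^2$ and $r\ge0$,
$\ \sum_{Z\ni x,\ \diam Z\ge r}\norm{H_Z}\le J(1+r)^{-2-\eps}$.
\item There is a unit vector $\psi$ with $H\psi=E\psi$ and
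$H-E\ge\gamma(1-|\psi\rangle\langle\psi|)$.
\end{enumerate}
\end{assumptions}

Bounded on-site terms and pair terms of norm $O(|x-y|^{-\alpha})$ with $\alpha>4$ satisfy (ii)
with $\eps=\min\{1,\alpha-4\}$. Assumptions \ref{ass} are in force throughout, and constants
$C,c>0$ depend only on $q,k,J,\eps,\gamma$. The marginal of $\psi$ on $A$ is $\rho_A$, its von Neumann
entropy is $S(A)$, and $I(A:B)=S(A)+S(B)-S(AB)$ for disjoint sets. Logarithms are natural.

\subsection{Locality}

Expansion in tensor products of Weyl operators gives the following fact.
\begin{equation}\label{eq:weyl}
\parbox{0.84\textwidth}{An operator $O$ supported on $Y$ is a linear combination of products
of one-site unitaries on $Y$, with coefficients of total modulus at most $q^{2|Y|}\norm O$.}
\end{equation}

We also need the Lieb--Robinson bound \cite{LR,H10} in the following standard form. Let $\cU$ be
the propagator over a time $t$ of $\sum_Zc_Z(s)H_Z$, where $c_Z(s)\in[0,1]$ and only terms of diameter
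at most $r$ occur. If $O$ and $O'$ are supported on $Y$ and $Y'$, then
\begin{equation}\label{eq:LR}
 \norm{[\cU O\cU^*,O']}\le C\norm O\norm{O'}\min\{|Y|,|Y'|\}\,e^{C|t|-\dist(Y,Y')/r}.
\end{equation}
The constants do not depend on $r$. By averaging over the unitaries outside a neighborhood
of $Y$, one obtains an approximation of $\cU O\cU^*$ supported in that neighborhood,
with an error bounded as in \eqref{eq:LR}.

\subsection{Typical Subspaces}

The \emph{weight} of a projection $\Pi$ on $\cH_A$ is $\tr\rho_A\Pi$. The next lemma is a
second-moment version of the concentration estimates in \cite{AHS,OAI}.

\begin{lemma}\label{lem:typ}
Let $A$ or its complement be finite and nonempty, and let $t\ge1$.
\begin{enumerate}[{\rm(i)}]
\item Some projection of rank at most $e^{S(A)+t}$ has weight at least $1-C|\partial A|/t^2$.
\item Every projection of rank at most $2e^{S(A)-t}$ has weight at most $C|\partial A|/t^2$.
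\end{enumerate}
\end{lemma}

\begin{proof}
Let $\psi=\sum_i\sqrt{p_i}\,e_i\otimes e_i'$ be the Schmidt decomposition. Under the law $(p_i)$
the variable $\kappa_i=-\log p_i$ has mean $S(A)$. Apply the gap inequality to
$\sum_i\kappa_i\sqrt{p_i}\,e_i\otimes e_i'$. Since $(H-E)\psi=0$, this gives
\[
 \gamma\operatorname{Var}\kappa\le-\frac12\sum_{i,l}\sqrt{p_ip_l}\,(\kappa_i-\kappa_l)^2
 \ip{e_i\otimes e_i'}{H\,e_l\otimes e_l'} .
\]
Only terms crossing $A$ contribute. We have $\sqrt{p_ip_l}\,(\kappa_i-\kappa_l)^2\le C(p_i+p_l)$, and
for unitaries $U,U'$ on the two sides the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:schur}
 \sum_{i,l}(p_i+p_l)\,|U_{il}|\,|U'_{il}|\le2 .
\end{equation}
By \eqref{eq:weyl}, a crossing term thus contributes at most $C\norm{H_Z}$. A crossing set $Z$
contains a site within distance $\diam Z$ of an edge of $\partial A$. Hence
\[
 \operatorname{Var}\kappa\le C\sum_{e\in\partial A}\sum_{x\in\Z^2}(1+\dist(x,e))^{-2-\eps}\le C|\partial A| .
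\]
For (i), project onto $\{\kappa\le S(A)+t\}$ and use Chebyshev's inequality. The weight in (ii) is at
most $\Pr(\kappa<S(A)-t/2)+2e^{-t/2}$.
\end{proof}

\section{A Subvolume Bound}\label{sec:sub}

This section follows the method of \cite[Section 3]{OAI}. The additional point is that one term
may now cross many of the nested regions.

\subsection{Optimal Nested Filters}

Consider finite sets $P_1\subset\dots\subset P_m$ and numbers $a_j\ge0$. Let $s_Z$ be the sum of
the $a_j$ for which $Z$ crosses $P_j$. Let $H'$ be a partial sum of $H$ containing only terms
with $s_Z\le\frac12$, and let $\psi'$ be a normalized ground state of $H'$ with energy $E'$. Set
\[
 \cM(a)=\max\norm{L_m\cdots L_1\psi'},\qquad L_j=\sigma_j^{a_j/2},
\]
where $\sigma_j$ ranges over the operators on $\cH_{P_j}$ with
$\sigma_j\ge\beta_j:=1/\dim\cH_{P_j}$ and $\tr\sigma_j\le2$.

The maximum does not increase if each $L_j$ may be multiplied on the left by a
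contraction on $\cH_{P_j}$. Indeed, a unitary can be moved to the far left by conjugating the later
factors, and contractions are convex combinations of unitaries.

\begin{lemma}\label{lem:filter}
For a maximizer, let $\phi=L_m\cdots L_1\psi'/\cM(a)$ and let $\phi_j$ be its marginal on $P_j$. Then
\[
 \ip\phi{H'\phi}\le E'+C\sum_Z\norm{H_Z}s_Z^2 .
\]
Moreover, if $a'$ arises from $a$ by replacing $a_j$ with $0$, then $\cM(a')\ge\cM(a)\tr(\phi_jL_j^{-1})$.
\end{lemma}

\begin{proof}
Discard the indices with $a_j=0$. We show by downward induction that $\sigma_j$ commutes with
$\phi_j$. If this holds for the indices above $j$, then $W=L_m\cdots L_{j+1}$ satisfies
\begin{equation}\label{eq:drop}
 \ip\phi{WOW^{-1}\phi}=\ip\phi{O\phi}\qquad\text{for all $O$ supported in }P_{j+1},
\end{equation}
where $P_{m+1}=\Z^2$. Replacing $L_j$ by an operator $L'$ on $\cH_{P_j}$ therefore produces a vector of norm at
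least $\cM(a)|\tr(\phi_jL'L_j^{-1})|$. For unitary $U$ the choice $L'=L_jU=U(U^*L_jU)$ cannot
increase the maximum. Hence $L_j^{-1}\phi_jL_j$ has trace norm equal to its trace, and is
self-adjoint. So $\phi_j$ commutes with $L_j^2$, completing the induction. The choice $L'=1$
gives the last assertion of the lemma.

Now vary $\sigma_j$ within a common eigenbasis, in which $\phi_j$ and $\sigma_j$ have eigenvalues
$p_i$ and $\varsigma_i$. The first-order conditions give $\mu>0$ with $p_i/\varsigma_i\le\mu$, and with equality
if $\varsigma_i>\beta_j$. Thus $\varsigma_i=\max\{\beta_j,p_i/\mu\}$, which implies
\begin{equation}\label{eq:clip}
 \sqrt{p_ip_l}\,(\varsigma_i/\varsigma_l)^{\pm1/2}\le p_i+p_l .
\end{equation}

Fix a term $H_Z$ of $H'$ with $s_Z>0$. The indices $j$ for which $Z$ crosses $P_j$ form an interval
$[j_1,j_2]$. For a product $U$ of one-site unitaries on $Z$, consider the entire function
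\[
 F_U(\mathbf z)=\ip\phi{W_{\mathbf z}UW_{\mathbf z}^{-1}\phi},\qquad
 W_{\mathbf z}=\sigma_{j_2}^{z_{j_2}}\cdots\sigma_{j_1}^{z_{j_1}} .
\]
Suppose that $\re z_j=\pm\frac12$ for one $j$ and that all other real parts vanish. The unitary
factors with indices up to $j$ act in $P_j$, so they turn $U$ into a product of unitaries on
$P_j$ and its complement. The factors with larger indices, applied to $\phi$ in decreasing
order, leave the marginal $\phi_j$ unchanged. By \eqref{eq:clip} and \eqref{eq:schur} we get $|F_U|\le2$.
By the three-lines theorem, the logarithm of the supremum of $|F_U|$ over the imaginary parts is a
convex function of the real parts. Hence $|F_U|\le2$ whenever $\sum_j|\re z_j|\le\frac12$.

Define $f_Z(z)$ like $F_U$, with $H_Z$ in place of $U$ and $z_j=za_j/2$. By \eqref{eq:weyl},
$|f_Z|\le C\norm{H_Z}$ on the disk $|z|\le1/s_Z$. Since $f_Z$ is real on the imaginary axis,
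$\re f_Z'(0)=0$. Cauchy's estimates give
\[
 |\re f_Z(1)-f_Z(0)|\le C\norm{H_Z}s_Z^2 .
\]
Let $L=L_m\cdots L_1$. The factors with $j<j_1$ commute with $H_Z$, and those with $j>j_2$ drop out by
\eqref{eq:drop}. Thus $\ip\phi{LH_ZL^{-1}\phi}=f_Z(1)$. For the same reasons, conjugation by $L$ does
not change the expectation of a term with $s_Z=0$. Summing over $Z$ and using $LH'L^{-1}\phi=E'\phi$ finishes the proof.
\end{proof}

\subsection{The Entropy of Rectangles}

The \emph{size} of a rectangle is the number of sites along its longer side.

\begin{proposition}\label{prop:sub}
There is $\vartheta\in(0,1]$, depending only on $q,k,J,\eps,\gamma$, such that
$S(X)\le C\ell^{2-\vartheta}$ for all rectangles $X$ of size at most $\ell$.
\end{proposition}

\begin{proof}
First let $X$ be a square of side $n$, and write $d(x)=\dist(x,X)$. For an integer $K\ge2$
use the sets $P_j=\{d\le j\}$, $n\le j\le Kn$, with $a_j$ proportional to $1/j$ and $\sum_ja_j=2$.
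If $x\in Z$ minimizes $d$, then $s_Z=0$ for $d(x)>Kn$, and always
$s_Z\le2\diam Z/(\max\{n,d(x)\}\log K)$. Assumptions \ref{ass}(ii) give
$\sum_{Z\ni x}\norm{H_Z}(\diam Z)^2\le C$, so that
\[
 \sum_Z\norm{H_Z}s_Z^2\le\frac C{\log^2K}\sum_{d(x)\le Kn}\max\{n,d(x)\}^{-2}\le\frac C{\log K}.
\]
Let $H'$ consist of all terms with $s_Z\le\frac12$. Then $\norm{H-H'}\le C/\log K$, and Lemma
\ref{lem:filter} yields $\ip\phi{H\phi}\le E+C/\log K$. Fix $K$ so large that the gap forces
$\norm{\phi-\psi}\le\frac18$, up to a phase. With the same $H'$, this remains true when some or all of the
$a_j$ are replaced by zero. In particular it holds for $\psi'$.

Choose $t=Cn^{3/2}$ so that the errors in Lemma \ref{lem:typ} for $X$, $P_j$ and $P_j\setminus X$ are
at most $(8Kn+8)^{-2}$. The spectral projection of $\sigma_j$ for $[e^{t-S(P_j)},\infty)$ has rank at
most $2e^{S(P_j)-t}$, so it maps $\phi$ to a vector of norm at most $\frac14$. Hence
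$\tr(\phi_jL_j^{-1})\ge\frac12e^{a_j(S(P_j)-t)/2}$. Removing the filters one at a time, we obtain
\[
 \cM(a)^2\le4^{Kn}\exp\Bigl(2t-\sum_ja_jS(P_j)\Bigr).
\]

For a lower bound, let $\Pi_X$ and $\Pi_j$ be the projections of Lemma \ref{lem:typ}(i) for $X$ and
$P_j\setminus X$. Then $\norm{\Pi_{Kn}\cdots\Pi_n\Pi_X\psi'}\ge\frac12$. So there is a rank-one
projection $\Pi$ on $\cH_X$ such that the $Q_j=\Pi\otimes\Pi_j$ satisfy
$\norm{Q_{Kn}\cdots Q_n\psi'}^2\ge\frac14e^{-S(X)-t}$. Taking $\sigma_j=\beta_j+Q_j/\rank Q_j$ and
inserting the contractions $Q_j$ gives
\[
 \cM(a)^2\ge\frac14\exp\Bigl(-S(X)-3t-\sum_ja_jS(P_j\setminus X)\Bigr).
\]
By strong subadditivity, $S(P_j)-S(P_j\setminus X)$ is nonincreasing in $j$. The two bounds therefore imply
\[
 S(P_{Kn})\le S(P_{Kn}\setminus X)+\tfrac12S(X)+Cn^{3/2}.
\]
Let $b=2K+1$, and let $S_n$ be the largest entropy of a square of side $n$. Since $P_{Kn}\setminus X$
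consists of $b^2-1$ such squares, $S_{bn}\le(b^2-\frac12)S_n+Cn^{3/2}$. Hence
$S_{b^m}\le C(b^2-\frac12)^m$. Finally, a rectangle of size at most $\ell$ can be tiled by squares of side
$b^m\asymp\sqrt\ell$, up to $O(\ell^{3/2})$ sites. Subadditivity gives the assertion.
\end{proof}

\section{A Positive Parent Hamiltonian}\label{sec:parent}

From now until the end of \S\ref{ssec:dec}, $X$ is a nonempty rectangle of size at most $\ell$ and $d(x)=\dist(x,X)$. We set
\begin{equation}\label{eq:par1}
 \zeta=\eps\vartheta/200,\qquad \lambda=\ell^\zeta,\qquad r_*=\ell^{1-\eps/6},
\end{equation}
and assume that $\ell$ exceeds a sufficiently large constant. All asymptotic statements refer to
$\ell\to\infty$ and are uniform in $H$, $\Lambda$ and $X$. A quantity is \emph{negligible} if it is
$O(\ell^{-N})$ for every $N$.

Time averaging under a gapped $H$ turns each term into an operator having $\psi$ as an eigenvector
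\cite[Appendix D]{Kit}. After centering, absolute values give positive terms that retain the gap
\cite{OAI}. In our setting the resulting operators would involve too many sites. We therefore
average under the short-range part of $H$ only, and treat the rest in the interaction picture, as in
\cite{FGCG}. The required change of frame is an adiabatic switching, in the spirit of \cite{Teu}.

\begin{proposition}\label{prop:parent}
There are a unitary $\cU$ and a finite sum $H^+=h_\infty+\sum_ih_i$ of positive semidefinite
operators with the following properties.
\begin{enumerate}[{\rm(i)}]
\item $h_\infty$ is supported in $\{d>\ell\}$. Each $h_i$ is supported on a set $Y_i$ meeting
$\{d\le\ell\}$, with $|Y_i|\le\lambda$ and $\diam Y_i\le Cr_*$. For all $x$ and $r\ge0$,
\begin{equation}\label{eq:tail}
 \sum_{i:\ x\in Y_i,\ \diam Y_i\ge r}\norm{h_i}\le\lambda(1+r)^{-2-\eps}.
\end{equation}
\item The lowest eigenvalue $E^+$ of $H^+$ is simple and at most $1/\ell$, and all others are at least
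$\gamma/2$. A normalized ground state $\Omega$ satisfies $\norm{\Omega-\cU\psi}=o(1)$.
\item $\cU$ is a propagator as in \eqref{eq:LR}, over a time at most $\lambda$, involving only terms of
diameter at most $r_*$ that meet $\{d\le3\ell\}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Define $t_0,r_0,r_1$ by $r_0=t_0^{6/\eps}$, $r_1=r_0t_0^2$ and $r_1^6=\lambda$. All three are positive
powers of $\ell$.

\emph{Step 1: switching off the long terms.} Delete from $H$ the terms that meet $\{d\le3\ell\}$ and have diameter
above $r_*$. Their total norm is $O(\ell^2r_*^{-2-\eps})=o(1)$. Write what remains as $H_0+V+H_{\rm ext}$. Here
$H_{\rm ext}$ contains the terms not meeting $\{d\le3\ell\}$, and the others belong to $H_0$ or $V$ according as their
diameter is at most $r_0$ or not. The norms of the terms of $H_0+V$ add up to $O(\ell^2)$.

Fix a smooth nonincreasing function $\chi_0$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$.
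Put $\chi(s)=\chi_0(s/t_0)$ and $f=-\chi'$. Let $\cU(s',s)$ be the propagator of $H_0+\chi(s)V$, and
$\cU=\cU(0,-t_0)$. This gives (iii). Differentiating $\cU(0,s)(H_0+\chi(s)V)\cU(0,s)^*$, we find
\begin{equation}\label{eq:switch}
 \cU(H_0+V)\cU^*=H_0+\int f(s)\,\cU(0,s)V\cU(0,s)^*\,ds .
\end{equation}
The terms of $H_{\rm ext}$ that do not commute with $\cU$ have total norm $O(\ell^2)$. By \eqref{eq:LR},
$\cU H_{\rm ext}\cU^*$ therefore differs negligibly from a self-adjoint $H^\circ_{\rm ext}$ supported in $\{d>2\ell\}$.

\emph{Step 2: expansion.} Let $H_Z(s)=e^{\im sH_0}H_Ze^{-\im sH_0}$. The Dyson series of the integral in
\eqref{eq:switch} is the sum, over tuples $\mathbf Z=(Z_0,\dots,Z_m)$ of terms of $V$, of the self-adjoint operators
\begin{equation}\label{eq:cluster}
 A_{\mathbf Z}=(-\im)^m\!\!\int\limits_{s_0<\dots<s_m}\!\! f(s_0)\chi(s_1)\cdots\chi(s_m)\,
 [H_{Z_m}(s_m),\dots[H_{Z_1}(s_1),H_{Z_0}(s_0)]\dots]\,d\mathbf s .
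\end{equation}
The remainder after the orders below $m$ has the form of the order-$m$ sum, with each integrand conjugated
by a unitary. We also use \eqref{eq:cluster}, with $m=0$, for the individual terms of $H_0$. Since $\int f=1$, these
operators add up to $H_0$. In all cases $\norm{A_{\mathbf Z}}\le C_ma_{\mathbf Z}$, where
$a_{\mathbf Z}=t_0^m\prod_j\norm{H_{Z_j}}$ will be called the \emph{mass} of $\mathbf Z$.

Let $Y_{\mathbf Z}$ be the $r_1$-neighborhood of $\bigcup_jZ_j$. Call $\mathbf Z$ \emph{connected} if every $Z_j$ with
$j\ge1$ is within distance $2r_1$ of an earlier member. Only times in $[-t_0,0]$ occur, and $r_1/r_0=t_0^2$.
By \eqref{eq:LR}, each $H_{Z_j}(s_j)$ is thus supported in the $r_1$-neighborhood of $Z_j$, up to a negligible relative
error. Consequently the disconnected tuples of any fixed length have a negligible total contribution. Also, $A_{\mathbf Z}$ differs
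from a self-adjoint $A^\circ_{\mathbf Z}$ supported on $Y_{\mathbf Z}$ by a negligible multiple of $a_{\mathbf Z}$.

The terms of $V$ within distance $O(r_1)$ of a given site have total norm $O(r_1^2r_0^{-2-\eps})=O(t_0^{-2})$.
Consider the connected tuples of $m+1$ terms of $V$ with a member within distance $O(r_1)$ of that site.
Summation along a spanning tree rooted at this member shows that their total mass is at most
\begin{equation}\label{eq:mass}
 C_m\,t_0^m\,(t_0^{-2})^{m+1}=C_m\,t_0^{-m-2}.
\end{equation}
We can therefore stop the series at a fixed order with a remainder $o(1)$. Retain the connected tuples
below this order and the terms of $H_0$, and set
\[
 H_1=\sum_{\mathbf Z\text{ retained}}A^\circ_{\mathbf Z}+H^\circ_{\rm ext}.
\]
Then $\norm{H_1-\cU H\cU^*}=o(1)$. So $H_1$ has a ground state $\psi_1=\cU\psi+o(1)$, with energy $E_1$ and a gap of at least $\gamma/2$.

The retained tuples have total mass $O(\ell^2)$, and satisfy $|Y_{\mathbf Z}|\le Cr_1^2$ and $\diam Y_{\mathbf Z}\le Cr_*$.
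Those with $x\in Y_{\mathbf Z}$ have total mass $O(r_1^2)$. If in addition $\diam Y_{\mathbf Z}\ge r\ge Cr_1$, then some
member has diameter at least $cr$. In the tree summation this member contributes $O(r_1^2r^{-2-\eps})$, and the
total mass obeys the same bound. Since $\lambda=r_1^6$, we obtain \eqref{eq:tail} for any operators on the sets
$Y_{\mathbf Z}$ with norms $O(a_{\mathbf Z})$.

\emph{Step 3: the terms are slow.} Evolving $A_{\mathbf Z}$ under $H_0$ translates all times in \eqref{eq:cluster} by the same amount,
and the domain of integration is invariant under such translations. Hence $\ad_{H_0}^NA_{\mathbf Z}$ is given, up to a phase, by the
same integral with the scalar factor differentiated $N$ times in the direction $(1,\dots,1)$. It has norm
$O(t_0^{-N}a_{\mathbf Z})$ and is localized on $Y_{\mathbf Z}$ as before.

Let $W$ be the sum of the $A_{\mathbf Z}$ over the retained tuples from $V$. Expand $(\ad_{H_0}+\ad_W)^NA_{\mathbf Z}$, and
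use the Leibniz rule to let each $\ad_{H_0}$ act on a single operator \eqref{eq:cluster}. Each $\ad_{H_0}$ then gives a
factor $O(t_0^{-1})$. In each $\ad_W$, up to negligible errors, only those tuples contribute whose sets $Y$ meet the
ones already present. The latter form a bounded number of squares of side $O(r_1)$, so \eqref{eq:mass}
gives a factor $O(t_0^{-2})$. The result has norm at most $C_Nt_0^{-N}a_{\mathbf Z}$.

Enumerate as $A_i^\circ$, $Y_i$, $a_i$ the retained operators, sets and masses for which $Y_{\mathbf Z}$ meets $\{d\le\ell\}$.
For fixed $N$, the operator $H^\circ_{\rm ext}$ does not contribute to $\ad_{H_1}^NA_i^\circ$, because each commutator
extends the support by only $O(r_*)$. The rest of $H_1$ has polynomially bounded norm and differs negligibly from $H_0+W$. Thus
$\norm{\ad_{H_1}^NA_i^\circ}\le C_Nt_0^{-N}a_i$. For $B_i=A_i^\circ-\ip{\psi_1}{A_i^\circ\psi_1}$ we conclude that
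\[
 \norm{B_i\psi_1}\le(2/\gamma)^N\norm{(H_1-E_1)^NA_i^\circ\psi_1}\le C_Nt_0^{-N}a_i .
\]
Since $N$ is arbitrary, $\sum_i\norm{B_i\psi_1}$ is negligible.

\emph{Step 4: absolute values.} Put $h_i=|B_i|$ and $h_\infty=|H_1-E_1-\sum_iB_i|$. Then (i) holds by Step 2. Moreover,
\[
 H^+\ge H_1-E_1\ge\tfrac\gamma2(1-|\psi_1\rangle\langle\psi_1|),\qquad
 \ip{\psi_1}{H^+\psi_1}\le2\sum_i\norm{B_i\psi_1},
\]
and these two inequalities imply (ii).
\end{proof}

\section{Imaginary Time Evolution of Tests}\label{sec:imag}

In this section we use only the positivity of the terms of $H^+$ and Proposition \ref{prop:parent}(i).
In addition to \eqref{eq:par1}, we fix
\begin{equation}\label{eq:par2}
 \eta=\frac1\lambda,\qquad r=\lceil\lambda^{6/\eps}\rceil,\qquad\theta=\lambda^{-6}r^{-2},\qquad
 n=\Bigl\lfloor\frac\ell{4\lambda r}\Bigr\rfloor,\qquad w=4nr .
\end{equation}
Thus $w\sim\ell/\lambda$.

\subsection{Tests and Their Norms}

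\begin{definition}
Let $\sR=\C^D$ be a reference space. A \emph{test} on $P\subset\Z^2$ is an operator $g\ge0$ on
$\sR\otimes\cH_P$ with $D^{-1}\tr_\sR g\le1$. The compact convex set of tests is denoted by $\cG(P)$.
For a vector $v$ in the tensor product of $\sR\otimes\cH_P$ with any finite-dimensional space, let
\[
 N_P(v)^2=\max_{g\in\cG(P)}\ip v{gv}.
\]
\end{definition}

A test has expectation at most one whenever the reference is maximally mixed and independent of the spins.
Up to normalization, $-\log N_P^2$ is a conditional min-entropy \cite{KRS}. We need only some direct
consequences of the definition. The function $N_P$ is a norm, it dominates the Hilbert norm, and it increases with $P$.
If $O$ is supported in $P$ or in its complement, then $N_P(Ov)\le\norm ON_P(v)$. By \eqref{eq:weyl}, an
operator $O$ supported on an arbitrary set $Y$ satisfies
\begin{equation}\label{eq:jump}
 N_P(Ov)\le q^{2|Y|}\norm O\,N_P(v).
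\end{equation}

\subsection{Two Analytic Lemmas}

We average norms by complex interpolation of families \cite{CCRSW}. Let $(N_z)_{|z|=1}$ be a piecewise
constant family of norms on a finite-dimensional complex space. Define the norm $\cN$ by
\begin{equation}\label{eq:interp}
 \cN(u)^2=\min\Bigl\{\int N_z(v(z))^2:\ v\in\mathbb H^2,\ v(0)=u\Bigr\}.
\end{equation}
Here $\mathbb H^2$ is the vector-valued Hardy space of the disk, and the integral is taken with respect to normalized arc length.
The minimum exists by weak compactness. A linear functional $\xi$ is \emph{dual} to $v$ for a norm $N$ if its
dual norm is $N(v)$ and $\xi(v)=N(v)^2$. Equivalently, $\re\xi$ is a subgradient of $\frac12N^2$ at $v$.

\begin{lemma}\label{lem:dual}
Let $v$ be a minimizer in \eqref{eq:interp}, and let $\xi_0$ be dual to $u$ for $\cN$. Then $N_z(v(z))=\cN(u)$
almost everywhere on the circle. There is a bounded holomorphic family of functionals $\xi_z$, $|z|<1$, extending $\xi_0$, whose
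boundary values are dual to $v(z)$ for $N_z$ almost everywhere.
\end{lemma}

\begin{proof}
The function $v$ minimizes $\frac12\int N_z(v'(z))^2-\re\xi_0(v'(0))$ over all $v'\in\mathbb H^2$. The integral is
convex and continuous on $L^2$. So it has a subgradient $\xi\in L^2$ at $v$ with $\int\xi_z(v'(z))=\xi_0(v'(0))$ for all
$v'\in\mathbb H^2$. This says that $\xi$ belongs to the Hardy space and has the value $\xi_0$ at the origin. As a subgradient
of an integral, $\xi_z$ is dual to $v(z)$ almost everywhere. The scalar $\mathbb H^1$ function $\xi_z(v(z))$ then has
the real boundary values $N_z(v(z))^2$, so it is constant. This also shows that $v$ and $\xi$ are bounded.
\end{proof}

The next lemma is the source of the diffusive scaling. A failure of positivity on a short part of the boundary
has only a quadratically small effect in the interior.

\begin{lemma}\label{lem:scalar}
Let $f$ be holomorphic in the upper half-plane with $|f|\le e^L$, where $L\ge1$. Suppose that its boundary values lie in $[0,1]$
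almost everywhere outside $[-b,b]$, and let $0<2Lb\le\beta\le\frac12$. Then
\begin{equation}\label{eq:sc1}
 \re f(\im)\ge-C\beta^2 .
\end{equation}
Suppose further that $\beta\le\theta\le\frac12$, and that there are a number $f_0$ and points
$x_j\in[2j\beta/\theta,(2j+1)\beta/\theta]$ with $|f(x_j)-f_0|\le\kappa$ for $j=1,2,3$. Then
\begin{equation}\label{eq:sc2}
 \re f(\im)\ge-C\beta^2(\theta+\kappa\theta^{-2}).
\end{equation}
\end{lemma}

\begin{proof}
By reflection, $f$ extends holomorphically to the complement of $[-b,b]$ in the Riemann sphere. The harmonic measure
of $[-b,b]$ at a point $z$ of the half-plane with $|z|\ge2b$ is at most $b/|z|$. So the two-constants theorem gives $|f|\le e$ for $|z|\ge\beta$.
Hence $f(z)=\sum_{m\ge0}c_mz^{-m}$ for $|z|>\beta$, with real coefficients, $|c_m|\le e\beta^m$ and $c_0\ge0$. It follows that
\[
 \re f(\im)=c_0-c_2+c_4-\dots\ge-|c_2|-C\beta^4,
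\]
which proves \eqref{eq:sc1}. Under the further hypothesis, the polynomial
$c_0-f_0+c_1(\theta/\beta)y+c_2(\theta/\beta)^2y^2$ is $O(\kappa+\theta^3)$ at the three uniformly separated points
$y=\beta/(\theta x_j)\in[0,1]$. Therefore $|c_2|\le C(\beta/\theta)^2(\kappa+\theta^3)$.
\end{proof}

\subsection{Moving Cuts}

Let $y$ be either of the $1$-Lipschitz functions $d-w$ and $4w-d$. For $0\le j\le2n-2$, divide the layer
$\{2jr\le y<(2j+1)r\}$ into \emph{cells} by intersecting it with the squares of a grid of mesh $r$.
Select each cell independently with probability $p\in[\frac13,\frac23]$, and put
\[
 R_j=\{y<2jr\}\cup\{\text{sites in the selected cells of layer }j\}.
\]
For all selections, $\{y<0\}\subset R_0\subset R_1\subset\dots\subset\{y<w\}$.

Divide the circle into $n$ equal consecutive arcs, numbered $0,\dots,n-1$. In each arc reserve a fixed subarc of relative
length $\eta$, and let $\Gamma$ be the union of these subarcs. At \emph{stage} $m\in\{0,\dots,n-1\}$, let $N_z$ be the
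Hilbert norm on $\Gamma$, and let $N_z=N_{R_{m+j}}$ on the rest of arc $j$. With $\cN$ as in \eqref{eq:interp}, set
\[
 \cF_{m,p}(u)=\mathbb E\,\cN(u)^2 .
\]

\begin{lemma}\label{lem:diff}
For every partial sum $H'$ of $H^+$ and every $u$, the right derivative at $s=0$ satisfies
\[
 \frac d{ds}\cF_{m,p}(e^{-sH'}u)\le\delta\,\cF_{m,p}(u)+\nu\,\partial_p\cF_{m,p}(u),
 \qquad\delta=C\eta,\quad\nu=\frac{C\lambda^3r^3}{\theta^4w}.
\]
\end{lemma}

\begin{proof}
Fix a selection of cells and $u\ne0$. By convexity, the right derivative of $\cN(e^{-sH'}u)^2$ equals $-2\re\xi_0(H'u)$ for some
$\xi_0$ dual to $u$. Take $v$ and $\xi_z$ from Lemma \ref{lem:dual}. To estimate the contribution of one term $h$,
normalize $\norm h=\cN(u)=1$ and consider the bounded holomorphic function
\[
 f(z)=\xi_z(hv(z)).
\]
Suppose that $z\in\Gamma$, or that the support of $h$ does not cross the region attached to $z$. Then
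$O\mapsto\xi_z(Ov(z))$ is a unital functional of norm one on the operators with that support. It is therefore a
state, and $f(z)\in[0,1]$. In particular, if no region is crossed, then $f$ is real on the circle and thus a nonnegative
constant. This disposes of $h_\infty$.

Let $h=h_i$. The set $Y_i$ can cross $R_j$ only if
\begin{equation}\label{eq:cross}
 \min_{Y_i}y<(2j+1)r\quad\text{and}\quad\max_{Y_i}y\ge2jr .
\end{equation}
The corresponding points $z$ lie in one arc of length $O((r+\diam Y_i)/w)$. On that arc $|f|\le q^{2\lambda}$,
by \eqref{eq:jump}. Map the disk to the upper half-plane so that the origin goes to $\im$ and the midpoint of the
arc goes to $0$. Lemma \ref{lem:scalar} applies with
\[
 \beta_i=C\lambda(r+\diam Y_i)/w=o(1),
\]
and gives $\re\xi_0(h_iu)\ge-C\beta_i^2$. We use this bound when $\diam Y_i\ge r$.

Now let $\diam Y_i<r$, so that $\beta_i/\theta=O(\lambda^8r^3/\ell)=o(1)$. At most one $j$ satisfies \eqref{eq:cross},
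and $Y_i$ meets at most four cells of that layer. Moreover $Y_i$ cannot meet both $\{y<2jr\}$ and $\{y\ge(2j+1)r\}$.
By selecting all of these cells, or none of them, we obtain a new family of regions, none of which is crossed by $Y_i$. Let $\cN'$
be its interpolated norm and $v'$ a minimizer for $u$. By the first part of the proof, $\ip{v'}{h_iv'}$ equals a constant $f_0$
almost everywhere on $\Gamma$.

The two families of norms are ordered. Both functionals in \eqref{eq:interp} remain convex after subtraction of
$\int_\Gamma\norm{\cdot}^2$. Using the minimizer of the larger as a competitor for the smaller, we obtain
\[
 \int_\Gamma\norm{v-v'}^2\le\Delta_i:=|\cN'(u)^2-\cN(u)^2| .
\]
The preimage of each of the three intervals in Lemma \ref{lem:scalar} is an arc of length at least $c\beta_i/\theta$, which is
much larger than $1/n$. It meets $\Gamma$ in a set of measure at least $c\eta\beta_i/\theta$. So it contains a point of $\Gamma$ at which
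$\norm v=1$ and $\norm{v-v'}^2\le C\theta\Delta_i/(\eta\beta_i)$, and at which
\[
 |f-f_0|\le2\norm{v-v'}+\norm{v-v'}^2\le\theta^3+2\theta^{-3}\norm{v-v'}^2 .
\]
We apply \eqref{eq:sc2} and undo the normalization. This gives
\begin{equation}\label{eq:short}
 -\re\xi_0(h_iu)\le C\norm{h_i}\bigl(\theta\beta_i^2\,\cN(u)^2+\beta_i\theta^{-4}\eta^{-1}\Delta_i\bigr).
\end{equation}

It remains to sum over $i$ and to average. Every $Y_i$ meets a fixed set of $O(\ell^2)$ sites. By \eqref{eq:tail} and
\eqref{eq:par2}, the total coefficient of $\cN(u)^2$ from both kinds of terms is at most
\[
 C\frac{\lambda^2}{w^2}\,\ell^2\lambda\,(\theta r^2+r^{-\eps})\le C\eta .
\]
For a cell $\mathsf c$, let $I_{\mathsf c}\ge0$ be the expected increase of $\cN(u)^2$ when $\mathsf c$ is changed from unselected to
selected. Differentiation of the product measure gives Russo's formula $\partial_p\cF_{m,p}(u)=\sum_{\mathsf c}I_{\mathsf c}$.
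The number $\Delta_i$ is at most the increase from selecting none to selecting all of the cells meeting $Y_i$. Switch
these cells one at a time. Every configuration of three cells has probability at least $3^{-3}$, so
$\mathbb E\Delta_i\le27\sum_{\mathsf c\cap Y_i\ne\emptyset}I_{\mathsf c}$. The terms meeting a given cell have total norm at most
$\lambda r^2$. The second part of \eqref{eq:short} therefore contributes at most $\nu\,\partial_p\cF_{m,p}(u)$.
\end{proof}

\subsection{The Operator Inequality}

\begin{theorem}\label{thm:dom}
Let $g_L\in\cG(\{d<w\})$ and $g_R\in\cG(\{d>4w\})$ be tests with separate references $\sR_L$ and $\sR_R$ of arbitrary dimension. Let
$0\le T\le\ell^2\lambda^{-102/\eps}$. Then there are tests $G_L\in\cG(\{d<2w\})$ and $G_R\in\cG(\{d>3w\})$ with
\[
 e^{-TH^+}(g_L\otimes g_R)^{1-\eta}\,e^{-TH^+}\le e^{C\eta T}\,G_L\otimes G_R .
\]
\end{theorem}

\begin{proof}
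We first treat one side, with $y=d-w$ or $y=4w-d$. Write $P=\{y<w\}$, and let $g\in\cG(\{y<0\})$ be the given test.

By Lemma \ref{lem:diff}, $s\mapsto e^{-\delta s}\cF_{m,p-\nu s}(e^{-sH'}u)$ is nonincreasing as long as the probability
stays in $[\frac13,\frac23]$. Also $\cF_{m,2/3}\le\cF_{m+1,1/3}$, since all regions grow from one stage to the next. Let
$\cF_\tau$ be obtained by passing through the stages in order, with $p$ rising from $\frac13$ to $\frac23$ at speed $\nu$ in each. Then
\begin{equation}\label{eq:evol}
 \cF_\tau(e^{-sH'}u)\le e^{\delta s}\cF_{\tau+s}(u)\qquad\text{for }\tau+s<n/(3\nu).
\end{equation}
By \eqref{eq:par2}, $n/(3\nu)\ge c\,\ell^2\lambda^{-29}r^{-12}>T$.

Next we convert \eqref{eq:evol} into an operator inequality. Contractions acting outside $\sR\otimes\cH_P$ do not increase
any $N_z$, and hence do not increase $\cN$. So $\cF_\tau(u)$ is a monotone function $\cF_\tau[\Sigma]$ of the unnormalized marginal $\Sigma$ of
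$u$ on $\sR\otimes\cH_P$. This function is continuous and homogeneous of degree one. It is subadditive, because
$N_z(v\oplus v')^2\le N_z(v)^2+N_z(v')^2$ for direct sums in the auxiliary space. Taking subgradients, which are positive by monotonicity, we get
\[
 \cF_\tau[\Sigma]=\max_{G\in\cK_\tau}\tr G\Sigma,\qquad
 \cK_\tau=\{G\ge0:\ \tr G\Sigma\le\cF_\tau[\Sigma]\text{ for all }\Sigma\ge0\}.
\]
The sets $\cK_\tau$ are compact and convex. Let $G\in\cK_\tau$. Applying \eqref{eq:evol} to purifications shows that every
state $\Sigma$ of the reference and all spins satisfies
\[
 \tr\bigl(e^{-sH'}Ge^{-sH'}\Sigma\bigr)\le e^{\delta s}\max_{G'\in\cK_{\tau+s}}\tr G'\Sigma .
\]
By the minimax theorem, one $G'\in\cK_{\tau+s}$ serves for all $\Sigma$. That is,
\begin{equation}\label{eq:step}
 e^{-sH'}Ge^{-sH'}\le e^{\delta s}G' .
\end{equation}

We claim that $g^{1-\eta}\in\cK_0$ and that $\cK_T\subset\cG(P)$. For the first claim we may assume $g>0$, by approximation. Let $\mu$ be
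holomorphic in the disk with $\mu(0)=1-\eta$, and with real part the Poisson integral of the indicator of the complement of $\Gamma$. For
every competitor $v$ in \eqref{eq:interp}, the function $g^{\mu/2}v$ belongs to $\mathbb H^2$. Hence
\[
 \ip u{g^{1-\eta}u}\le\int\ip v{g^{\re\mu}v}\le\int N_z(v)^2 ,
\]
which proves the first claim. For the second, constant competitors give $\cN\le N_P$. So $\cF_T[D^{-1}1\otimes\sigma]\le1$ for every state $\sigma$ on $\cH_P$.
This means that $D^{-1}\tr_\sR G\le1$ for all $G\in\cK_T$.

Finally we combine the two sides. Write $H^+=H_L+H_M+H_R$, where $H_L$ contains the terms meeting $\{d<2w\}$, and $H_R$ contains $h_\infty$ and the
terms meeting $\{d>3w\}$. No $Y_i$ meets both sets, since $r_*=o(w)$. Thus $H_L$ commutes with the tests of the right side,
$H_R$ commutes with those of the left side, and $H_M\ge0$ commutes with both. Put $s=T/N$ and
$W=e^{-sH_L}e^{-sH_R}e^{-sH_M}$. Applying \eqref{eq:step} alternately on the two sides, $N$ times each, gives
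\[
 (W^N)^*(g_L\otimes g_R)^{1-\eta}\,W^N\le e^{2\delta T}\,G_L^{(N)}\otimes G_R^{(N)}
\]
with tests $G_L^{(N)}$ and $G_R^{(N)}$ of the required kind. The Trotter formula and compactness finish the proof.
\end{proof}

\section{The Area Law}\label{sec:area}

\subsection{Decoupling}\label{ssec:dec}

\begin{proposition}\label{prop:dec}
Let $\ell$ be sufficiently large and let $X$ be a rectangle of size at most $\ell$. If $\dist(X,F)>5\ell^{1-\zeta}$, then
\[
 I(X:F)\le C\ell^{-\zeta}S(X)+C\sqrt\ell .
\]
\end{proposition}

\begin{proof}
By monotonicity we may take $F=\{d>5w\}$. Abbreviate $I=I(X:F)$.

\emph{Step 1: the frame.} Let $U_L$ and $U_R$ be the propagators obtained from $\cU$ by keeping only the terms inside
$\{d<w\}$ and $\{d>4w\}$, respectively, and let $U=U_L\otimes U_R$. The omitted terms have total norm $O(\ell^2)$ and
distance at least $w-r_*$ from $X\cup F$. By Duhamel's formula and \eqref{eq:LR}, $\cU O\cU^*-UOU^*$ is negligible,
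uniformly over contractions $O$ on $X\cup F$. The four classes of tests in Theorem \ref{thm:dom} are invariant under
conjugation by $U$. So that theorem also holds for $U^*H^+U$. We replace $H^+$ by this operator and $\Omega$ by $U^*\Omega$.
By Proposition \ref{prop:parent}(ii), the marginal $\omega$ of $\Omega$ on $X\cup F$ now satisfies $\norm{\omega-\rho_{XF}}_1=o(1)$.

\emph{Step 2: the tests.} Choose $t=C\sqrt\ell$ so that the conclusions of Lemma \ref{lem:typ} for $X$, $F$ and $XF$ hold with
errors at most $10^{-3}$, with weights now computed in $\omega$. Order the eigenvectors of $\omega_X$ by decreasing eigenvalue. Let
$\Pi_X$ project onto those with index in $(e^{S(X)-t},e^{S(X)+t}]$, and let $D=\rank\Pi_X$. Then $\Pi_X$ has weight at least $1-2\cdot10^{-3}$, and
\[
 e^{S(X)-t}\le D\le e^{S(X)+t},\qquad\Pi_X\omega_X\Pi_X\le e^{t-S(X)} .
\]
Let $\Pi_{XF}$ be given by Lemma \ref{lem:typ}(i), and put $Q=\Pi_X\Pi_{XF}\Pi_X$. The operator $D^{-1}\tr_XQ$ on $\cH_F$ has trace at most
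$e^{S(F)-I+2t}$. Let $\Pi_F$ be its spectral projection for $[0,e^{3t-I}]$. Then $1-\Pi_F$ has rank at most $e^{S(F)-t}$, and hence
weight at most $10^{-3}$. In particular,
\begin{equation}\label{eq:three}
 \norm{\Pi_{XF}\Pi_F\Pi_X\Omega}\ge\tfrac34 .
\end{equation}
Identify $\sR_L$, $\sR_R$ and the range of $\Pi_X$ with $\C^D$, and let $\Phi=D^{-1/2}\sum_je_j\otimes e_j$. Define
\[
 g_L=D^2|\Phi\rangle\langle\Phi|\quad\text{on }\sR_L\otimes\cH_X,\qquad
 g_R=e^{I-3t}\,\Pi_FQ\Pi_F\quad\text{on }\sR_R\otimes\cH_F .
\]
Both are tests. Since $I\le2S(X)$, we have $\norm{g_L\otimes g_R}\le e^{4S(X)}$. Write $g=(g_L\otimes g_R)^{1-\eta}$.

\emph{Step 3: a lower bound.} Let $\Phi'\in\sR_L\otimes\sR_R$ satisfy $\norm{\Phi'-\Phi}\le\frac14e^{-t}$, and write
$\Phi'=(1\otimes B)\Phi$. Then
\[
 \norm{(B-1)\Pi_X\Omega}\le e^{(t-S(X))/2}\sqrt D\,\norm{\Phi'-\Phi}\le\tfrac14 .
\]
Contracting $\Omega\otimes\Phi'$ with $\Phi$ on $\sR_L\otimes\cH_X$ gives $D^{-1}B\Pi_X\Omega$, with the factor $X$ transferred to $\sR_R$.
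Since $0\le Q\le1$, we have $g_R^{1-\eta}\ge e^{(1-\eta)(I-3t)}\Pi_FQ\Pi_F$. Together with \eqref{eq:three}, this yields
\begin{equation}\label{eq:lower}
 \norm{g^{1/2}(\Omega\otimes\Phi')}\ge\tfrac12D^{-\eta}e^{(1-\eta)(I-3t)/2}.
\end{equation}

\emph{Step 4: an upper bound.} Let $T=4S(X)/\gamma$. By Proposition \ref{prop:sub} and \eqref{eq:par1}, this time is admissible in Theorem \ref{thm:dom}.
The resulting tests $G_L$ and $G_R$ have expectation at most one in $\Omega\otimes\Phi$. Let $u$ be the projection of this vector
onto the joint spectral subspace on which both are at most $64e^{2t}$. By Markov's inequality, $\norm{u-\Omega\otimes\Phi}\le\frac14e^{-t}$.
Theorem \ref{thm:dom} gives
\[
 \norm{g^{1/2}e^{-TH^+}u}\le64\,e^{2t+C\eta T}.
\]
The component of $u$ in the ground space is $\Omega\otimes\Phi'$, with $\Phi'$ as in Step 3. The other component contributes
at most $e^{2S(X)}e^{-\gamma T/2}=1$ to the left-hand side. With \eqref{eq:lower}, we arrive at
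\[
 \tfrac12e^{-TE^+}D^{-\eta}e^{(1-\eta)(I-3t)/2}\le64\,e^{2t+C\eta T}+1 .
\]
Since $E^+\le\eta=\ell^{-\zeta}$, taking logarithms proves the assertion.
\end{proof}

\subsection{The Main Result}

\begin{theorem}\label{thm:main}
Under Assumptions \ref{ass} there is a constant $C=C(q,k,J,\eps,\gamma)$ such that
\[
 S(A)\le C|\partial A|\qquad\text{for every finite }A\subset\Z^2 .
\]
\end{theorem}

\begin{remark}
If $\Lambda$ is an $L\times L$ square and $A\subset\Lambda$, it suffices to count the set $\partial_\Lambda A$ of boundary edges
with both endpoints in $\Lambda$. This is clear if $|\partial_\Lambda A|\ge L$, since $|\partial A|\le|\partial_\Lambda A|+4L$. Otherwise some row and some
column contain no such edge, and then all such rows and columns lie on the same side of the cut. As $S(A)=S(\Lambda\setminus A)$, we may
assume that they lie outside $A$. Every row or column meeting $A$ then contains an edge of $\partial_\Lambda A$, so
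$|\partial A|\le3|\partial_\Lambda A|$. For finite range, \cite{OAI} proves such an intrinsic bound on all induced subgraphs, with the range measured in the subgraph.
This has no direct counterpart here, since our terms may reach across holes of $\Lambda$.
\end{remark}

\begin{remark}
The theorem implies the same bound for the R\'enyi entropies of order above one. For orders below one, such a bound is false even for finite range \cite{Kuw}.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Call a finite nonempty set \emph{simple} if both it and its complement are connected in the nearest-neighbor graph.
Its boundary edges are then dual to one closed curve. It suffices to treat simple sets. Indeed, by subadditivity we may
assume that $A$ is connected. Each component of its complement is then either simple or the complement of a simple set.
The boundaries of these components partition $\partial A$, and by purity the sum of their entropies is at least $S(A)$.

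Let $M$ be the supremum of $S(X)/\operatorname{size}(X)$ over all nonempty rectangles. It is finite because $\Lambda$ is finite. Let $\ell_0$ be a
large power of two. We show that every simple set satisfies
\begin{equation}\label{eq:boot}
 S(A)\le C\bigl(\ell_0^2+M\ell_0^{-\zeta}\bigr)|\partial A|,
\end{equation}
with $C$ independent of $\ell_0$. Applied to rectangles, this gives $M\le4C\ell_0^2+4CM\ell_0^{-\zeta}$. A sufficiently large
constant $\ell_0$ then yields $M\le8C\ell_0^2$, and \eqref{eq:boot} becomes the theorem.

Consider the dyadic squares that are maximal with the property that their neighborhood of width equal to their side lies in $A$.
Keep those of side at least $\ell_0$. They are disjoint, and they cover all but $C\ell_0^2|\partial A|$ sites of $A$. A kept square
of side $\ell$ lies within distance $C\ell$ of the boundary curve, whose length is $|\partial A|\ge\ell$. So there are at most
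$C|\partial A|/\ell$ kept squares of side $\ell$.

Put $b=b(\ell)=\lceil5\ell^{1-\zeta}\rceil\le\ell/4$. In coordinates in which a kept square is $[0,\ell)^2$, define its
\emph{core} to be $[0,\ell-b)^2$ and its two \emph{strips} to be
\[
 [\ell-b,\ell)\times[b,\ell-2b)\qquad\text{and}\qquad[b,\ell-2b)\times[\ell-b,\ell).
\]
The rest of the square consists of four rectangles of size at most $2b$. Let $A_1$ be the union of all cores, $A_2$ the
union of all strips, and $A_0=A\setminus(A_1\cup A_2)$. Summing over dyadic $\ell\ge\ell_0$, we obtain
\[
 S(A_0)\le C\bigl(\ell_0^2+M\ell_0^{-\zeta}\bigr)|\partial A| .
\]

Two distinct squares are separated along one of the axes. Cores avoid a margin of width $b$ along the right and upper sides of their
square, and strips avoid such a margin along the left and lower sides. The two strips of one square are also more than $b$ apart.
Hence two distinct cores, or two distinct strips, belonging to squares of sides $\ell\le\ell'$ have distance more than $b(\ell)$.
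Enumerate the cores as $X_1,X_2,\dots$ by decreasing side of their square. The chain rule gives
\[
 I(A_1:A^c)\le\sum_jI(X_j:A^cX_1\cdots X_{j-1}),
\]
and Proposition \ref{prop:dec} applies to every summand. The same holds for the strips. Therefore
\[
 I(A_1:A^c)+I(A_2:A^c)\le C\sum_{\ell\ge\ell_0\text{ dyadic}}\frac{|\partial A|}\ell\bigl(M\ell^{1-\zeta}+\sqrt\ell\bigr)
 \le C\bigl(M\ell_0^{-\zeta}+1\bigr)|\partial A| .
\]
On the other hand, purity and subadditivity give
\begin{align*}
 I(A_1:A^c)+I(A_2:A^c)&=2S(A)+S(A_1)+S(A_2)-S(A_0A_2)-S(A_0A_1)\\
 &\ge2S(A)-2S(A_0).
\end{align*}
This proves \eqref{eq:boot}.
\end{proof}

\section{Conclusion and Outlook}

In two dimensions, a gap above a unique ground state implies the area law for all few-body interactions whose
tails decay faster than those of an $r^{-4}$ potential by some power. No sign condition, symmetry or smoothness of the couplings is needed.
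The restriction $\alpha>4$ enters through the second moment of the interaction in \S\ref{sec:sub} and \S\ref{sec:imag}, and through the
truncation and the small parameter in \S\ref{sec:parent}. We have no reason to believe that it is sharp. The range $2<\alpha\le4$, which
contains dipolar interactions, is not covered by our argument. Neither are degenerate ground states or higher dimensions.

\end{document}
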